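\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\p{\partial}
\def\s{\sigma}
\def\e{\varepsilon}
\def\G{\Gamma}
\def\B{{\cal B}}
\def\C{{\cal C}}
\def\K{{\cal K}}
\def\M{{\cal M}}
\def\im{{\rm Im\,}}
\def\tr{{\rm tr\,}}
\def\bbZ{{\mathbb Z}}
\def\bbC{{\mathbb C}}
\def\bbR{{\mathbb R}}
\def\bbH{{\mathbb H}}
\def\bbE{{\mathbb E}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title{The amoeba of the stochastic heat equation on a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The law of the Floquet spectral curve of the heat operator with a doubly periodic white noise potential is found exactly. It is a Harnack curve of infinite genus. The holes of its amoeba have independent exponential areas, and these areas determine the curve through a Monge-Amp\`ere equation. In the KPZ scaling the amoeba converges, up to a translation, to a random tropical curve whose cells have independent exponential areas.
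\end{abstract}

\section{Introduction}

Let $P(z,w)$ be a holomorphic function on $(\bbC^*)^2$. Its amoeba \cite{gkz} is the set of points $(a,y)=(\log|z|,\log|w|)$ with $P(z,w)=0$. The Ronkin function of $P$ and its Legendre transform are
\beq\label{ronkin}
R(a,y)=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}\log|P(e^{a+i\phi},e^{y+i\phi'})|\,d\phi\,d\phi',
\qquad \s(m,n)=\sup_{a,y}\,(am+yn-R).
\eeq
The function $R$ is convex. On each component of the amoeba complement it is affine, with an integer gradient $s=(m,n)$ \cite{pr}. Such a component, a {\it hole}, gives an atom at $s$ of the Monge-Amp\`ere measure $\M\s(U)={\rm Area}\,\p\s(U)$.

The curves with amoebas of maximal area are the simple Harnack curves \cite{mr}. By the work of Kenyon, Okounkov and Sheffield \cite{kos,ko}, they are the spectral curves of planar periodic difference operators with positive weights. For these curves
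\beq\label{MA}
\M\s=\pi^2\,dm\,dn+\sum_s I_s\,\delta_s
\eeq
inside the Newton polygon. The areas $I_s$ of the holes are global coordinates on the space of Harnack curves with given points at infinity. Krichever \cite{kr} carried amoebas and Ronkin functions over to arbitrary curves with two imaginary normalized differentials. His last example comes from the heat operator, and there the polygon is replaced by the half-plane $\bbH=\{(m,n):n>0\}$. For analytic doubly periodic potentials, the spectral curves of this operator, the {\it heat curves}, were constructed in \cite{kr89,fkt}.

In this paper we determine the heat curve when the potential is {\it space-time white noise} $\xi$ on a torus of width $L$ and duration $T$. The equation
\beq\label{she}
\p_t\psi=\tfrac12\,\p_x^2\psi+\xi\,\psi
\eeq
is then the stochastic heat equation, and $\log\psi$ solves the KPZ equation. The curve records all Floquet multipliers of (\ref{she}). In particular, the outer boundary of its amoeba gives the free energy of the continuum directed polymer in the doubly periodic environment, as a function of the tilt. We prove three theorems.

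First, equation (\ref{MA}) holds in $\bbH$, and {\it the areas $I_{m,n}$, $m\in\bbZ$, $n\geq1$, are independent exponential random variables with}
$$\bbE\,I_{m,n}=L/n$$
(Theorem \ref{main}). This is exact for all $L$ and $T$. Second, {\it the areas determine the curve} (Theorem \ref{unique} and Corollary \ref{determine}), so the first theorem describes its whole law. Third, let $L\to\infty$ with $T$ proportional to $L^{3/2}$. Then $\s/\sqrt L$ converges in law, modulo multiples of $n$, to the unique stationary solution of the random Minkowski problem
$$\M\s=\sum_{m\in\bbZ,\ n\geq1}n^{-1}E_{m,n}\,\delta_{(m,n)},$$
where the $E_{m,n}$ are independent standard exponential variables (Theorem \ref{kpz}).

The regime $T\asymp L^{3/2}$ is the relaxation regime of the periodic KPZ equation. Variance bounds in it were proved by Dunlap, Gu and Komorowski \cite{dgk}. For limit theorems for lattice models, and for the periodic KPZ fixed point and directed landscape, see \cite{bl,bll,acs}. Those works do not treat the Floquet spectrum.

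The principle that a Gaussian or Gibbs measure should turn suitable actions into independent exponential variables is due to McKean and Vaninsky \cite{mv}. They established a form of it for the one-dimensional cubic Schr\"odinger equation, and theirs is the closest earlier result that we know. Periods on a spectral curve were used as actions by Flaschka and McLaughlin \cite{fm}. Our integration by parts is the classical KMS identity (see \cite{as}), and the use of covers in Section 2 follows \cite{kos}. We reach (\ref{she}) through a periodic version of the O'Connell-Yor polymer \cite{oy}, by an intermediate disorder limit in the sense of \cite{akq,nica}. Facts about Monge-Amp\`ere measures that we use without proof are in \cite{fig}, and facts about convergence of convex functions are in \cite{rw}.

\section{Amoebas of differential-difference operators with positive coefficients}

Fix $N\geq3$. Let $\B$ be the space of $N$-tuples $B=(B_j)_{j\in\bbZ/N}$ of continuous real $L$-periodic functions with zero mean, with the supremum norm. Consider the equations
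\beq\label{sys}
\psi_j'=\mu_j\,\psi_{j-1},\qquad \mu_j=e^{B_{j-1}-B_j},\qquad \psi_{j-N}=w\,\psi_j .
\eeq
They form a system $\psi'=A(x,w)\psi$ for $(\psi_1,\ldots,\psi_N)$. Let $M(w)$ be its monodromy over $[0,L]$, with eigenvalues $|\nu_1|\geq\cdots\geq|\nu_N|$. Then $\det M=1$, and $M(0)$ is unipotent. Adding constants to the $B_j$ conjugates $M$ by a positive diagonal matrix. In this section and the next, $R$ and $\s$ refer to the function
$$F(z,w)=\det(1-zM(w)).$$

\begin{lem}\label{pos}
Let $1\leq m\leq N-1$.

(i) If $(-1)^{m-1}w>0$, then all minors of order $m$ of $M(w)$ are positive. Hence $|\nu_m|>|\nu_{m+1}|$ and $\nu_1\cdots\nu_m>0$.

(ii) Let $M$ be a real matrix with positive minors of orders $m\pm1$, for example $M(w)$ with $(-1)^mw>0$. Then $\psi_1,\psi_2$ are coordinates on the real invariant plane $V_m$ belonging to $\nu_m,\nu_{m+1}$.
\end{lem}
\noindent{\it Proof.} On the $m$-th exterior power, the nonzero entries of $A$ are $\mu_2,\ldots,\mu_N$ and $(-1)^{m-1}w\mu_1$. They describe the jumps of $m$ excluding particles around a ring, which connect any two configurations. So the Dyson series gives a positive matrix, and the Perron-Frobenius theorem applies.

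In (ii), the same theorem shows that $V_m$ lies in an $(m+1)$-plane with positive Pl\"ucker coordinates, and is orthogonal to an $(m-1)$-plane with positive Pl\"ucker coordinates. By the theorem of Gantmacher and Krein \cite{gk}, a nonzero $\psi\in V_m$ then has at most $m$ sign changes, whatever signs are given to its zero entries. It also has at least $m-1$ sign changes when its zero entries are deleted. If $\psi_1=\psi_2=0$, the first count exceeds the second by at least two, which is impossible. The lemma is proved.

For $1\leq m\leq N$ let $\Sigma_m$ be the sector $(m-1)\pi/N<\arg k<m\pi/N$. For $k\in\Sigma_m$ put $\nu(k)=\nu_m(k^N)$. If $B=0$, then $\nu(k)=e^{Lk}$, and the corresponding Bloch solution is $\psi_j=k^{-j}e^{kx}$.

\begin{lem}\label{harnack}
The function $\phi\mapsto|\nu(re^{i\phi})|$ is strictly decreasing on the union of the sectors. The eigenvalue $\nu(k)$ is simple and holomorphic in each sector. Its Bloch solution has no vanishing components, and $\im(\psi_1/\psi_2)>0$ for all $x$.
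\end{lem}
\noindent{\it Proof.} Take finitely many $w$ in the upper half-plane, of equal modulus and with arguments in $\pi\mathbb Q$. Choose $q$ with $w^q=|w|^q$ for all of them. Regard (\ref{sys}) as a system with $qN$ levels and parameter $|w|^q$. Its monodromy is $\bigoplus_{\omega^q=1}M(\omega|w|)$. By Lemma \ref{pos} it has at most two eigenvalues of any given modulus. An eigenvalue of $M(w)$ and the conjugate eigenvalue of $M(\bar w)$ are already two such. Therefore the numbers $|\nu_j(w)|$, for all $j$ and all chosen $w$, are distinct.

This holds for every $B$, so their order is the same as for $B=0$. That proves strict monotonicity on rational angles, and by continuity on all angles. The moduli of the eigenvalues of $M(w)$, $w\notin\bbR$, are the values of $|\nu|$ at $N$ different angles. Hence these eigenvalues are simple.

For a rational angle, $\psi$ and $\bar\psi$ span the complexification of one of the planes $V_m$ of the large system. So $\im(\psi_1\bar\psi_2)\neq0$, and its sign is the same as for $B=0$. By density and the open mapping theorem, the meromorphic function $\psi_1/\psi_2$ of $k$ maps each sector into the open upper half-plane. By cyclic symmetry so does every $\psi_{j-1}/\psi_j$. The lemma is proved.

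Define $\log\nu(k)=\int_0^L\mu_2\,\psi_1/\psi_2\,dx$. It extends continuously to the boundary of each sector. It tends to $0$ as $k\to0$, because $\nu\to1$ and the branch depends continuously on $B$. The harmonic function $\p_\phi\log|\nu|$ is negative, so $\im\log\nu$ increases with $|k|$. On the positive axis $\im\log\nu=0$.

On the ray $\arg k=\pi m/N$, $1\leq m\leq N-1$, the eigenvalues $\nu_m,\nu_{m+1}$ are either conjugate or real of the same sign. Thus the two boundary values of $\im\log\nu$ are continuous nondecreasing functions of $|k|$ that start from $0$ and have the same cosine. Hence they coincide. Denote them by $\pi\theta_m(y)$, where $y=N\log|k|$. The real part of $\log\nu$ jumps by
$$h_m(y)=\log|\nu_m/\nu_{m+1}|,$$
which vanishes unless $\theta_m(y)\in\bbZ$. So $\log\nu$ is holomorphic across the ray wherever $\theta_m\notin\bbZ$. For a lattice point $s=(m,n)$ with $1\leq m\leq N-1$ and $n\geq1$, we call the interval $G_s=\{y:\theta_m(y)=n\}$ a {\it gap}.

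For real $m\in[0,N]$ put
$$\Phi_B(m,y)=\frac N\pi\int_0^{\pi m/N}\log|\nu(e^{y/N+i\phi})|\,d\phi .$$
By the Cauchy-Riemann equations $\p_y\Phi_B=\pi^{-1}\im\log\nu$. So $\Phi_B$ is convex in $y$ and concave in $m$. Jensen's formula gives
\beq\label{partial}
R(a,y)=\max_{0\leq m\leq N}\,(am+\Phi_B(m,y)),\qquad \s(m,n)=\sup_y\,(ny-\Phi_B(m,y)).
\eeq

\begin{lem}\label{bounds}
For $B,\tilde B\in\B$ we have
$$\frac{NL}\pi\sin\frac{\pi m}N\ e^{y/N}=\Phi_0(m,y)\leq\Phi_B(m,y)\leq\Phi_{\tilde B}(m,\,y+2N\|B-\tilde B\|).$$
\end{lem}
\noindent{\it Proof.} Choose odd $m_q$ with $m_q/q\to m$. Let $r_q$ be the Perron root of the $m_q$-th exterior power of the monodromy with $qN$ levels and parameter $e^{qy}$. Then $q^{-1}\log r_q$ is a Riemann sum converging to $\Phi_B(m,y)$. The entries of this exterior power are sums of integrals of products of the $\mu_j$, with positive coefficients. Hence $\log r_q$ is convex in $B$ and increasing in the $\mu_j$.

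Averaging the translates of $B$ gives the first inequality. Multiplying all $\mu_j$ by $c$ is equivalent to multiplying $w$ by $c^N$, and this gives the second. The lemma is proved.

In particular $\p_y\Phi_B\to\infty$ as $y\to\infty$ for $0<m<N$. So every gap is a nonempty compact interval, possibly a point.

\begin{prop}\label{MAN}
Equation (\ref{MA}) holds in the half-strip $0<m<N$, $n>0$, with $I_s=\int_{G_s}h_m\,dy$. The function $h_m$ is concave on $G_s$. The curve $F=0$ is the closure of the set of points
\beq\label{curve}
(z,w)=(e^{a\mp i\pi n},\,e^{y\pm i\pi m}),\qquad (a,y)\in\p\s(m,n),\quad (m,n)\notin\bbZ^2 .
\eeq
Moreover, with constants independent of $B$,
\beq\label{lip}
|I_s(B)-I_s(\tilde B)|\leq C\,(1+\|B\|+\|\tilde B\|)\,\|B-\tilde B\|,
\eeq
\beq\label{location}
-y\leq C(1+\|B\|),\qquad e^{y/N}\leq C(1+\|B\|)\qquad\mbox{for } y\in G_s .
\eeq
\end{prop}
\noindent{\it Proof.} By (\ref{partial}), away from the lattice points the relation $(a,y)\in\p\s(m,n)$ means that, for some $k$,
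$$-\log\nu(k)=a-i\pi n,\qquad N\log k=y+i\pi m .$$
This gives (\ref{curve}). The exterior product of two holomorphic differentials vanishes, so $da\wedge dy=\pi^2dm\wedge dn$ in each sector, as in \cite{pr,kr}. The points with $m\in\bbZ$, $n\notin\bbZ$ are mapped into graphs of continuous functions, which have zero area. For a lattice point, $\p\s(s)$ is the convex set
$$\{y\in G_s,\ \ -\log|\nu_m|\leq a\leq-\log|\nu_{m+1}|\}.$$
This proves (\ref{MA}) and the concavity.

By Lemma \ref{bounds}, $|\s-\tilde\s|\leq2Nn\|B-\tilde B\|$. Take a test function $\chi$ supported near $s$ with $\chi(s)=1$. The cofactor matrix of a Hessian is divergence free, so (\ref{MA}) gives
$$I_s(B)-I_s(\tilde B)=\tfrac12\int(\s-\tilde\s)\ {\rm cof}(D^2\s+D^2\tilde\s):D^2\chi .$$
The mass of the Hessian of a convex function is locally bounded by a constant times its supremum norm. Hence (\ref{lip}) holds.

Let $y\in G_s$. Convexity gives $1\leq n\leq\Phi_B(m,y+1)$, and by Lemma \ref{bounds} this implies the first bound in (\ref{location}). With $y_0=-2N\|B\|$ we also have
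$$\Phi_0(m,y)\leq\Phi_B(m,y)\leq\Phi_B(m,y_0)+n(y-y_0)\leq C+ny+2Nn\|B\|,$$
which implies the second. The proposition is proved.

\section{Areas of the holes as action variables}

Write $b=B'$. For a function $f$ on $\B$ define the mean zero gradient $\nabla f$ by
$$\delta f=\langle\nabla f,\delta b\rangle=\sum_j\int_0^L(\nabla f)_j\,\delta b_j\,dx .$$
The Hamiltonian vector field $X_f$ is $\p_\tau B=\nabla f$. Thus $X_fg=-\langle\nabla f,\p_x\nabla g\rangle$.

Near the ray $\arg k=\pi m/N$ we use the coordinate $\eta=N\log k-i\pi m$. The sector $\Sigma_m$ lies below the real $\eta$-axis. If $\gamma$ is a thin counterclockwise contour around $G_s$, then
\beq\label{action}
I_s=\oint_\gamma\log\nu(k)\,d\eta .
\eeq
The eigenvalue is simple on $\gamma$, and the same contour serves for nearby $B$. So $I_s$ and $X_s:=X_{I_s}$ are real analytic on $\B$.

The function $I_s$ is not identically zero. Indeed, at $B=0$ the monodromy on $V_m$ at the point $G_s$ is a real scalar $\nu$. Take the basis formed by $k^{-j}e^{kx}$ and its conjugate. In this basis the first variation of the monodromy has zero diagonal and off-diagonal entries $\nu\beta$, $\nu\bar\beta$, where
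$$\beta=\frac1N\sum_j\int_0^Le^{2\pi i(nx/L-mj/N)}\,\delta b_j\,dx .$$
If $\beta\neq0$, the double eigenvalue splits into two real ones.

\begin{lem}\label{periodic}
The flow of $X_s$ is complete and preserves $F$. Its time one map is the identity.
\end{lem}
\noindent{\it Proof.} By (\ref{lip}), $\|X_s\|\leq C(1+\|B\|)$, so the flow is complete.

Let $\Pi(x,k)=\psi\otimes\psi^*$ be the spectral projector of $\nu(k)$ for the monodromy based at $x$. Here $\psi^*$ solves the adjoint system $(\psi_j^*)'=-\mu_{j+1}\psi^*_{j+1}$. We have $\delta A=[A,\delta B]$ and $\Pi'=[A,\Pi]$, so
$$\delta\log\nu=\int\tr(\Pi\,\delta A)\,dx=\sum_j\int\Pi_{jj}\,\delta b_j\,dx.$$
Up to additive constants, the flow is therefore $\p_\tau B_j=\oint_\gamma\Pi_{jj}\,d\eta$. We use it in this form.

Let $\psi,\psi^*$ belong to the parameter $w_1$, and let $\varphi$ solve (\ref{sys}) with a parameter $w\neq w_1$. Define $S_j$ by
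$$S_j-S_{j-1}=\psi_j^*\varphi_j,\qquad S_{j-N}=(w/w_1)S_j.$$
Then $S_j'=-\mu_{j+1}\psi^*_{j+1}\varphi_j$, since both sides have the same differences and the same multiplier. Consequently
$$(\psi_jS_{j-1})'-\mu_j\psi_{j-1}S_{j-2}=\mu_j(\Pi_{j-1,j-1}-\Pi_{jj})\,\varphi_{j-1}.$$
So $\p_\tau\varphi_j=\psi_jS_{j-1}$ is compatible with $\p_\tau B_j=\Pi_{jj}$. Note that $S_0=\frac w{w_1-w}\sum_1^N\psi_j^*\varphi_j$. Let $\Pi_<$ be the strictly lower triangular part of $\Pi$, and put
$$\C(w)=\oint_\gamma\Big(\frac w{w_1-w}\,\Pi(k_1)+\Pi(k_1)_<\Big)d\eta_1,\qquad \p_\tau Y=\C Y,\quad Y|_{\tau=0}=1 .$$
The matrix $Y(\tau,x,w)$ is periodic in $x$. It maps the solutions of (\ref{sys}) at time $0$ to the solutions at time $\tau$. Hence $F$ is preserved.

Shrinking $\gamma$, we see that $\C$ and $Y$ are holomorphic on the $w$-sphere outside the cut $(-1)^m\exp G_s$. Enlarging $\gamma$ past $w=k^N$, we see that $\C+2\pi i\,\Pi(k)$ is holomorphic in a neighborhood of the cut. The matrix $Y\exp(2\pi i\tau\,\Pi|_{\tau=0})$ solves the linear equation with this coefficient, so it is holomorphic there too. At $\tau=1$ the exponential equals $1$.

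Thus $Y(1,x,w)$ is holomorphic on the sphere, and so is independent of $w$. It is lower unipotent at $w=0$ and upper triangular at $w=\infty$. Hence it is the identity, and all $\mu_j$ return to their initial values. The lemma is proved.

Suppose that $I_s>0$. Put
$$Z=\int_{G_s}h_m^2\,dy,\qquad y_*=Z^{-1}\int_{G_s}y\,h_m^2\,dy .$$
Both numbers depend only on $F$. Let $\psi$ be a real eigenvector of $M((-1)^me^{y_*})$ with eigenvalue $\nu_m$. By Lemma \ref{pos} the angle
$$\vartheta_s=\arg(\psi_1+i\psi_2)\in\bbR/\pi\bbZ$$
is well defined.

\begin{lem}\label{winding}
Along the loop of translations $B(\cdot+\tau)$, $0\leq\tau\leq L$, the angle $\vartheta_s$ increases by $\pi n$. Along the flow of $X_{s'}$ over $0\leq\tau\leq1$ it increases by $\pi\delta_{ss'}$.
\end{lem}
\noindent{\it Proof.} These increments do not change if $y_*$ is replaced by another interior point of $G_s$. They also do not change if $\psi$ is multiplied by a loop of positive diagonal matrices.

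For $k$ in a sector, $\psi_1/\psi_2+i$ stays in the upper half-plane. So $\arg(\psi_1+i\psi_2)$ increases by $\im\log\nu(k)$ over a period in $x$. Letting $k$ tend to the gap from $\Sigma_m$ proves the first statement.

For the second, consider the closed loop $\psi(\tau,k)=Y(\tau,0,k^N)\psi(0,k)$, and the winding number of $\psi_1+i\psi_2$ along it. This number is locally constant in the sectors. By Lemma \ref{pos}(ii) it is also locally constant at the points of the rays where $\theta_m\notin\bbZ$ and $k^N$ is off the cut. It vanishes for large positive $k$, where $\psi$ is a positive vector. So it vanishes everywhere.

Now let $k$ tend from $\Sigma_m$ to an interior point of $G_s$ at which $k^N$ is not an end of the cut. There $\psi=e^{i\alpha(\tau)}\psi^{\rm real}$, with $(\im\C)\psi^{\rm real}=(\p_\tau\alpha)\,\psi^{\rm real}$. The increment of $\vartheta_s$ is minus that of $\alpha$.

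Write $s'=(m',n')$, and let $\Pi_j$ be the projector of $\nu_j$. The sum $\Pi(\eta)+\overline{\Pi(\bar\eta)}=\Pi_{m'}+\Pi_{m'+1}$ is holomorphic inside $\gamma$, so $\C$ is real for real $w$ off the cut. Its jump across the cut was found above. It follows that $\im\C=-\pi(\Pi_{m'}-\Pi_{m'+1})$ on the side $\im\eta<0$ of the cut. If $k^N$ lies on the cut, then $m\equiv m'\pmod2$, and $m=m'$ forces $s=s'$. Hence $\p_\tau\alpha=-\pi\delta_{ss'}$. The lemma is proved.

From now on the $B_j$ are independent standard Brownian bridges on $[0,L]$ with their means subtracted. Thus $b$ is white noise on the mean zero functions. Let $J$ be the least number of intervals covering $[0,L]$ on each of which all $B_j$ oscillate by at most $1$. Then $\|B\|\leq J$. Successive Brownian exit times show that $\bbE\,e^{CJ}<\infty$ for every $C$. Call a quantity {\it tame} if it is bounded by $Ce^{CJ}$. A dot denotes the derivative along translations of $B$.

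\begin{lem}\label{tame}
The function $g=Z^3e^{2i\vartheta_s}$, extended by zero to $\{I_s=0\}$, is of class $C^1$. The quantities $g$, $\dot g$ and $\sup_x|\p_x\nabla g|$ are tame. On each set $\{I_s\geq\e\}$, $1/g$ is tame as well.
\end{lem}
\noindent{\it Proof.} By (\ref{location}), $|y|\leq CJ$ and $|k|\leq CJ$ on $G_s$. On a covering interval with left end $x_i$ use the variables $|k|^je^{B_j(x_i)}\psi_j$. In these variables the coefficients of (\ref{sys}) are at most $e^2|k|$. Passing to the next interval costs a factor of at most $e$. Hence all propagators inside $[0,L]$ are tame.

It follows that $M$, $\p_yM$, $\dot M=[A(0),M]$ and the kernel $\delta M/\delta B_j(x)$ are tame. Keeping one term of the Dyson series shows that the reciprocals of the minors of orders $m\pm1$ are tame.

Let $\hat M\in SL_2(\bbR)$ represent $M|_{V_m}/\sqrt{\nu_m\nu_{m+1}}$ in the coordinates $\psi_1,\psi_2$. By Lemma \ref{pos}(ii), $\hat M$ is a smooth semialgebraic function on the set of matrices whose minors of orders $m\pm1$ are positive. A continuous semialgebraic function on a closed semialgebraic set grows at most polynomially. So $\hat M$ and its differential are polynomially bounded in the entries of $M$ and the reciprocals of these minors. Thus they are tame.

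On the gap $|\tr\hat M|=2\cosh(h_m/2)$, so $h_m^2$ is a smooth function of the trace with bounded derivative. It vanishes at the ends of the gap. Hence $Z$ and $Zy_*$ are $C^1$, and they and their derivatives are tame. By concavity,
$$h_m(y_*)\geq Z^{-1}\int_{G_s}h_m^3\,dy\geq(Z/|G_s|)^{1/2}.$$
The variation of an eigenline of $\hat M$ is at most $C\|\delta\hat M\|/h_m$. So the derivatives of $\vartheta_s$ are bounded by $Z^{-2}$ times a tame quantity. This proves the statements about $g$. The last statement follows from $Z\geq I_s^2/|G_s|$. The lemma is proved.

\begin{theo}\label{OY}
The areas $I_{m,n}$, $1\leq m\leq N-1$, $n\geq1$, are independent exponential random variables with means $L/n$.
\end{theo}
\noindent{\it Proof.} The zero set of a nonzero analytic function has Gaussian measure zero. So all $I_s$ are positive almost surely.

Let $f,g$ be $C^1$ functions such that $f$, $g$, $\nabla f$, $\p_x\nabla g$ and $\dot g$ are square integrable. Then
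\beq\label{kms}
\bbE\,[X_fg]=\bbE\,[f\dot g].
\eeq
Indeed, if $f_r,g_r$ are the symmetric Wiener chaos kernels, both sides equal $-\sum_r r\cdot r!\,\langle f_r,\p_{x_1}g_r\rangle$.

First take $f=I_s$, and let $g$ be a smooth compactly supported function of finitely many Fourier coefficients. Since $I_s$ is translation invariant, (\ref{kms}) gives $\bbE[X_sg]=0$. So the Gaussian measure is a stationary solution of the continuity equation of $X_s$. By the superposition principle in $\bbR^\infty$ \cite[Theorem 7.1]{at}, a solution of the continuity equation with integrable coefficients is the family of marginals of a measure on integral curves. Since $\bbE\|X_s\|<\infty$, these curves solve the equation in $\B$, where solutions are unique. Hence the flow of $X_s$ preserves the measure.

Now let $S$ be a finite set of indices, $s\in S$, and $\chi\in C_c^\infty((0,\infty)^S)$. Apply (\ref{kms}) to the function $g$ of Lemma \ref{tame} and to $f=\chi(I)/g$. This is allowed by that lemma and (\ref{lip}). We have $X_gg=0$, and $Z$ is conserved by all the flows. So
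$$\sum_{s'\in S}\bbE\,[\p_{s'}\chi(I)\,X_{s'}\vartheta_s]=\bbE\,[\chi(I)\,\dot\vartheta_s].$$
Average the term with index $s'$ over the flow of $X_{s'}$, and average the right side over translations. By Lemma \ref{winding},
$$\bbE\,[\p_s\chi(I)]=\frac nL\,\bbE\,[\chi(I)].$$
Thus the law $\rho$ of $(I_s)_{s\in S}$ satisfies $\p_s\rho=-(n/L)\rho$ on the open orthant, for each $s\in S$. So it is a constant multiple of $\prod_s e^{-nI_s/L}dI_s$. The theorem is proved.

\section{The heat curve of white noise}

Let $\xi$ be white noise on $[0,T]\times\bbR/L\bbZ$ with its spatial mean removed. We understand (\ref{she}) in the It\^o sense. Restoring the mean multiplies all solutions by one function of $t$, which only translates the amoeba.

For $z=e^\zeta$ consider the solutions with $\psi(t,x-L)=z\,\psi(t,x)$. Writing $\psi=e^{-\zeta x/L}f$, we obtain an evolution operator $\K(\zeta)$ over $[0,T]$ on $L^2(\bbR/L\bbZ)$. It is the product of the evolutions over the two halves of $[0,T]$. These are given by their chaos series, and are Hilbert-Schmidt and entire in $\zeta$ (see the estimates below). So $\K$ is of trace class.

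\begin{dfn}
The heat curve $\G$ is the zero set of $P(z,w)=\det(1-w\K(\zeta))$. From now on $R$ and $\s$ are defined by (\ref{ronkin}) for this $P$.
\end{dfn}

Let $\lambda(a)$ be the logarithm of the spectral radius of the positive operator $\K(a)$, $a\in\bbR$. Its kernel dominates that of $\K(a+i\phi)$. By Jensen's formula,
\beq\label{outer}
R\geq0,\qquad \{R=0\}=\{y\leq-\lambda(a)\}.
\eeq

Put $c=L/T$. The Galilean map $\psi\mapsto e^{cx+c^2t/2}\psi(t,x+ct)$ replaces the noise by $\xi(t,x+ct)$. It replaces $(z,w)$ by $(ze^{-cL},\,wze^{-cL/2})$, and hence it acts on $\s$ by
\beq\label{shear}
\s(m,n)\ \longmapsto\ \s(m+n,n)-\frac{L^2}T\Big(m+\frac n2\Big).
\eeq
This shear preserves the law of $\xi$. It is ergodic, because it has no finite orbits on the Fourier modes with nonzero spatial frequency.

We now approximate $P$ by the functions $F$ of Section 2. Let $N$ be even and $\delta=T/N$. Let $V(r)$ be the variance of $B_j(r)-B_j(0)$, and let
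$$p(r)=c_N\,e^{-\kappa r+V(r)/2},\qquad r>0,$$
be a probability density, with mean $\bar r$. As $\kappa\to\infty$, the density of $\kappa r$ tends to $e^{-r}$. So we can choose $\kappa\sim\delta^{-1/2}$ in such a way that $d=N\bar r/L$ is an integer. On functions with $\psi(x-L)=z\psi(x)$, $|z|<e^{\kappa L}$, define
$$K_j\psi(x)=c_N\int_0^\infty e^{-\kappa r+B_j(x)-B_j(x-r)}\psi(x-r)\,dr,\qquad P_N(z,w)=\det(1-wz^{-d}K_N\cdots K_1).$$

\begin{lem}\label{approx}
We have
\beq\label{PN}
P_N(z,w)=(1-ze^{-\kappa L})^{-N}\,F(ze^{-\kappa L},\ c_N^N\,wz^{-d}).
\eeq
Under a suitable coupling, $P_N\to P$ locally uniformly, in probability.
\end{lem}
\noindent{\it Proof.} Expand the logarithms of the two determinants in traces. Both are integrals over closed paths on $\bbR/L\bbZ\times\bbZ/N$ which move to the right and jump from level $j-1$ to level $j$ with weight $\mu_j$. A path that winds $m$ times in $x$ and $n$ times in $j$ carries the factor $(ze^{-\kappa L})^m(c_N^Nwz^{-d})^n$ on both sides. On the left it has $n$ base points and the coefficient $1/n$. On the right it has $m$ base points and the coefficient $1/m$. The paths without jumps occur only on the right, where they cancel the prefactor. This proves (\ref{PN}).

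Conjugate the $K_j$ by translations through multiples of $\bar r$, and pass to periodic functions. Then $z^{-d}K_N\cdots K_1$ becomes $\tilde K_N\cdots\tilde K_1$, where
$$\tilde K_jf(x)=\int_0^\infty p(r)\,e^{\zeta(r-\bar r)/L}\ e^{\tilde B_j(x)-\tilde B_j(x-r)-V(r)/2}\,f(x-r+\bar r)\,dr$$
and $\tilde B_j(x)=B_j(x+j\bar r)$. We couple by $\tilde B_j'=\delta^{-1/2}\int_{(j-1)\delta}^{j\delta}\xi\,dt$.

We claim that the product over each half of the indices converges to the corresponding evolution of (\ref{she}), in mean square for the Hilbert-Schmidt norm, with bounds locally uniform in $\zeta$. By holomorphy and the continuity of Fredholm determinants, the claim implies the lemma. It suffices to prove weak convergence and convergence of the norms.

Pair the product with the Wick exponential of a smooth function $\varphi(t,x)$ of zero spatial mean. Then $\tilde K_j$ is replaced by a deterministic operator of norm at most $1+C\delta$. On smooth functions this operator equals
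$$1+\delta\big(\tfrac12(\p_x-\zeta/L)^2+\varphi(j\delta,x)\big)+o(\delta).$$
So the product converges to the evolution with potential $\varphi$. This is the pairing of the evolution of (\ref{she}) with the same exponential. Weak convergence follows once the norms are bounded.

For the norms, use the Fourier basis $e^{2\pi iqx/L}$ and put $Q_{qq'}=\bbE|(\tilde K_j)_{qq'}|^2$. By independence and translation invariance, the mean square norm of the product is $\sum_{q,q'}(Q^{N/2})_{qq'}$. Write $Q={\rm diag}(\beta_q)+D$, where $\beta_q=|\bbE(\tilde K_j)_{qq}|^2$ and $D$ is the matrix of variances.

The densities of $\kappa r$ converge, and have uniformly bounded variation and uniform exponential tails. Hence $\beta_q\leq e^{C\delta}(1+\delta q^2/C)^{-1}$. The covariance of two of the random weights in $\tilde K_j$ is $e^O-1$. Here $O$ is the periodized overlap of the two intervals minus $rr'/L$, and $O$ is bounded. Therefore
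$$D_{qq'}\leq C\delta,\qquad \delta^{-1}D_{qq'}\to L^{-1}1_{q\neq q'},\qquad \sum_qD_{qq'}+\sum_qD_{q'q}\leq C\sqrt\delta,\qquad \sum_q\beta_q^{\,l}\leq\frac C{\sqrt{l\delta}}$$
for $1\leq l\leq N$. The third bound is Parseval's identity together with the bound $Cr$ for the variance of a weight.

Expand $Q^{N/2}$ in powers of $D$. Consider a term with $i$ factors $D$, separated by diagonal runs of lengths $l_0,\ldots,l_i$, not all zero. Summing its indices from both ends towards a nonempty run bounds it by
$$C^{i+1}\delta^i\prod_j((l_j+1)\delta)^{-1/2}.$$
The sum over the lengths is at most $C^{i+1}/\sqrt{i!}$. The remaining term $D^{N/2}$ is negligible, since $\sum Q_{qq'}\leq C\delta^{-1/2}$. For fixed $i$ the sum converges, by dominated convergence, to the squared norm of the $i$-th chaos of the evolution of (\ref{she}). The lemma is proved.

\begin{theo}\label{main}
For all $L,T>0$ the function $\s$ is almost surely finite on $\bbH$, and
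$$\M\s=\pi^2\,dm\,dn+\sum_{m\in\bbZ,\ n\geq1}I_{m,n}\,\delta_{(m,n)} .$$
The masses $I_{m,n}$ are the areas of the holes of the amoeba of $\G$. They are independent exponential random variables with means $L/n$. The curve $\G$ is the closure of the set (\ref{curve}), where $(m,n)\in\bbH$, and its amoeba map is at most two-to-one.
\end{theo}
\noindent{\it Proof.} Pass to a subsequence along which $P_N\to P$ almost surely. Then the Ronkin functions $R_N$ converge to $R$. By (\ref{PN}), for $a<\kappa L$ the function $R_N$ is obtained from the Ronkin function of $F$ by a unimodular affine change of variables. We extend it to the plane by the same formula.

Its Legendre transform $\s_N(m,n)$ equals that of $F$ at $(m+dn,n)$, up to a linear function. So $\s_N$ satisfies (\ref{MA}) in the domain $0<m+dn<N$, $n>0$. Its masses $I_s^N$ have the law given in Theorem \ref{OY}. Since $d\asymp\sqrt N$, these domains exhaust $\bbH$.

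Let us show that $\s$ is finite on $\bbH$. The set $\{\s<\infty\}$ is convex and contains the origin. By (\ref{shear}), the law of its section at a given height $n>0$ is invariant under translation by $n$. So this section is empty or a full line. Hence either the set contains $\bbH$, or $\p_yR$ is bounded.

In the second case Jensen's formula shows that $\K$ has finitely many nonzero eigenvalues for almost all $z$. Then $P$ is a polynomial in $w$. The event $P\equiv1$ is shear invariant and $\bbE\,\tr\K(0)>0$, so this event has probability zero. If $P$ has degree $n\geq1$ in $w$, the amoeba complement contains a vertical half-strip, on which $\nabla R$ is a lattice point $s=(m,n)$. On each compact part of the half-strip, $P_N$ eventually has no zeros and has the same winding numbers as $P$. So $I_s^N\to\infty$. This has probability zero, since the law of $I_s^N$ does not depend on $N$.

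It follows that $\s_N\to\s$ locally uniformly in $\bbH$. The Monge-Amp\`ere measures then converge weakly. This gives the equation, the convergence $I_s^N\to I_s$, and the law of the masses.

The graphs of the subdifferentials also converge, so the set (\ref{curve}) lies in $\G$. Conversely, by Hurwitz's theorem every point of $\G$ is a limit of zeros of $P_N$. So it has the form (\ref{curve}) with some $(m,n)\in\p R(a,y)$, possibly a lattice point. If $z\notin\bbR$, then $n\notin\bbZ$. Such points are dense in $\G$, because $P(z,0)=1$. This proves the description of $\G$. It also shows that the interior of $\p\s(s)$ is the hole with gradient $s$.

Finally, a convex function of two variables with $\M\s\geq\pi^2\,dm\,dn$ is strictly convex, by Alexandrov's theorem. By (\ref{outer}), the origin is the only point outside $\bbH$ where $\s$ is finite. So $\p R(a,y)$ is a single point, and there are at most two points of $\G$ over $(a,y)$. The theorem is proved.

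\section{The Monge-Amp\`ere equation with random masses}

Let $E=(E_{m,n})_{m\in\bbZ,\,n\geq1}$ be independent standard exponential variables. For a convex function $\s$ on $\bbH$ and real $n>0$ put
$$f_n(u)=\s(nu,n)/n,\qquad \lambda_n(a)=\sup_u\,(au-f_n(u)).$$

\begin{dfn}
Let $\e\geq0$ and $v>0$. A random convex function $\s$ on $\bbH$, defined jointly with $E$, is a {\it stationary solution of type $(\e,v)$} if:

(a) $\M\s=\e\,dm\,dn+\sum n^{-1}E_{m,n}\,\delta_{(m,n)}$;

(b) the limit $f_0(u)=\lim_{n\downarrow0}f_n(u)$ exists and is finite for all $u$;

(c) the joint law of the fields $E_{m,n}$ and $f_n(u)-vu^2/2$ is invariant under the shift $m\mapsto m+n$, $u\mapsto u+1$.
\end{dfn}

No growth condition is imposed. By (b) and convexity, $f_n$ increases with $n$ and is continuous in $(u,n)$ for $n\geq0$. By (c), $f_0$ is superlinear. So $\lambda_n$ is finite for $n\geq0$ and decreases with $n$. The field $\lambda_n(a)-a^2/2v$ is stationary under $a\mapsto a+v$.

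\begin{lem}\label{mean}
For a stationary solution,
$$\bbE\int_0^v(\lambda_0-\lambda_n)\,da=\frac1n\int_0^n\Big(\frac{\e t^2}2+\lfloor t\rfloor\Big)dt .$$
\end{lem}
\noindent{\it Proof.} Let $A_{ij}$ be the area of the part of $\p\s(\{0<n\leq t,\ i\leq m/n<i+1\})$ that lies in the strip $jv\leq a<(j+1)v$. By (c), $\bbE A_{ij}$ depends only on $i-j$. Hence
$$\bbE\sum_iA_{i0}=\bbE\sum_jA_{0j}=\e t^2/2+\lfloor t\rfloor .$$
The function $t\lambda_t(a)$ is concave in $t$. The vertical section of $\p\s(\{0<n\leq t\})$ at $a$ is an interval of length $\lambda_0(a)-\p_t^+(t\lambda_t(a))$. It remains to integrate in $t$. The lemma is proved.

\begin{lem}\label{exist}
For the heat curve, $\s/\sqrt L$ is a stationary solution of type $(\pi^2/L,\ L^{3/2}/T)$, with $E_{m,n}=nI_{m,n}/L$. If $T=L^{3/2}/v$ and $L\to\infty$, these solutions and their functions $\lambda_0$ are tight after adding deterministic multiples of $n$ to $\s$. All limit points are stationary solutions of type $(0,v)$. In particular, solutions of every type exist.
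\end{lem}
\noindent{\it Proof.} Properties (a) and (c) follow from Theorem \ref{main} and (\ref{shear}). The directional derivative of $\s$ at the origin is the support function of $\{R=0\}$. So (\ref{outer}) gives (b), with $\lambda_0(a)=L^{-1/2}\lambda(\sqrt L\,a)$.

Start (\ref{she}) from $\psi(0,x)=e^{B(x)}$, where $B$ is an independent Brownian bridge. Then $\log\psi(T,\cdot)-\log\psi(T,0)$ is again a Brownian bridge \cite{fq}. By \cite[Theorem 1.1]{dgk}, the variance of $\log\psi(T,0)$ is $O(T^{2/3})=O(L)$ when $L$ is any fixed multiple of $T^{2/3}$. The spatial mean of the noise, which is kept in \cite{dgk}, contributes a term of variance $T/L=o(L)$.

The spectral radius of the positive operator $\K(0)$ lies between the minimum and the maximum of $\psi(T,x)/\psi(0,x)$. Hence $\lambda_0(0)$ is tight after a deterministic centering. By stationarity and convexity, $\lambda_0$ is tight for locally uniform convergence. By Lemma \ref{mean} so is $n\lambda_n(a)$, which is convex in $a$ and concave in $n>0$.

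Take a limit point jointly with $E$. It is stationary, and hence superlinear in $a$. So the Legendre transforms in $a$ converge, and (a) holds by the weak continuity of $\M$. The bound of Lemma \ref{mean} passes to the limit and gives $\lambda_n\uparrow\lambda_0$ as $n\downarrow0$. This implies (b). The lemma is proved.

We next find the behavior of a solution at infinity. Put
$$\alpha=2,\quad \varrho(n)=\e,\quad \omega(n)=\e n^2/6\qquad\mbox{if }\e>0,$$
$$\alpha=1,\quad \varrho(n)=1/n,\quad \omega(n)=n/2\qquad\mbox{if }\e=0 .$$
In both cases $(n\omega)''=n\varrho$.

\begin{lem}\label{blow}
For a stationary solution, as $K\to\infty$,
$$K^{-\alpha}f_{Kn}(K^{\alpha/2}u)\ \longrightarrow\ vu^2/2+\omega(n)/v$$
in probability, uniformly on compact subsets of $\{n\geq0\}$.
\end{lem}
\noindent{\it Proof.} The left side corresponds to the function $K^{-\alpha-1}\s(K^{1+\alpha/2}m,Kn)$. By the law of large numbers its Monge-Amp\`ere measure tends to $\varrho(n)\,dm\,dn$. By stationarity the rescaled $f_0$ and $\lambda_0$ tend to $vu^2/2$ and $a^2/2v$. By Lemma \ref{mean} the rescaled functions $n\lambda_n(a)$ are tight. Every limit point has the form
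$$\Lambda=\frac{na^2}{2v}-D(a,n),\qquad D\geq0,\qquad \bbE\int_{a_1}^{a_2}D\,da\leq(a_2-a_1)\,\frac{n\omega(n)}v .$$
So $\Lambda$ is superlinear in $a$, and its Legendre transform in $a$ solves $\det D^2\s=\varrho$. In the plane, solutions with a smooth positive right side are smooth and strictly convex. Therefore $\Lambda_{nn}+\varrho\Lambda_{aa}=0$. The function $U=D-n\omega/v$ satisfies the same linear equation.

Let $U_1$ be the convolution of $U$ in $a$ with a Schwartz function whose Fourier transform has compact support. Put $r(n)=n^{-1}\sup_a\bbE|U_1(a,n)|$. Then $r(n)=O(n)$ on bounded intervals. The derivative $\p_a^2U_1$ is a convolution of $U_1$ with a fixed integrable function, so $\bbE|\p_a^2U_1|\leq Cn\,r(n)$. Since $r(n)\to0$ as $n\to0$,
$$U_1(a,n)=-\int_0^n(n-t)\,\varrho(t)\,\p_a^2U_1(a,t)\,dt,\qquad r(n)\leq C\int_0^nt\varrho(t)\,r(t)\,dt .$$
Gronwall's inequality gives $r=0$. Hence $U=0$, which proves the convergence for $n>0$. It is uniform up to $n=0$, because $f_n$ is monotone in $n$. The lemma is proved.

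Solutions with the same masses but different $v$ can now be compared.

\begin{lem}\label{compare}
Let $\s,\tilde\s$ be stationary solutions of types $(\e,v)$ and $(\e,\tilde v)$, $v<\tilde v$, with the same $E$. Put $W(u,n)=\tilde f_n(u)-f_n(u)$. Then almost surely $W(\cdot,0)$ is convex, and $W(u,n)\leq W(u,0)$.
\end{lem}
\noindent{\it Proof.} Let $\ell(u)$ be an affine function. We use two facts.

First, {\it no component of $\{W>\ell\}$ or $\{W<\ell\}$ in the closed half-plane $n\geq0$ is bounded.} Indeed, a bounded component corresponds to a bounded open set in the $(m,n)$-plane, whose closure can meet $\{n=0\}$ only at the origin. The convex functions $\tilde\s$ and $\s+n\ell(m/n)$ agree on its boundary and have the same Monge-Amp\`ere measure. By the comparison principle they agree inside, which is a contradiction.

Second, by Lemma \ref{blow}, along some sequence $K\to\infty$ the rescaled $W$ converges almost surely to
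$$(\tilde v-v)\,u^2/2-(1/v-1/\tilde v)\,\omega(n).$$
By convexity the one-sided $u$-derivatives converge too. Fix a large $A$, and let $\Omega_K$ be the rectangle $|u|\leq AK^{\alpha/2}$, $0\leq n\leq K$. Then, for large $K$ in the sequence, {\it $W-\ell$ is positive on the lateral sides of $\Omega_K$, and on the top side it has exactly two zeros, with signs $+,-,+$.}

Suppose that $W(\cdot,0)$ is not convex. Then for some $\ell$ the function $W-\ell$ has signs $-,+,-$ at three points of the line $n=0$. By the first fact each negative point is joined inside $\{W<\ell\}$ to the top or a lateral side of $\Omega_K$. By the second fact both paths end on the negative interval of the top side. So the two points are joined by a path in $\{W<\ell\}$. This path encloses the positive point, contrary to the first fact. Thus $W(\cdot,0)$ is convex. By the second fact it is superlinear.

Now suppose that $W(u_0,0)<c<W(u_0,n_0)$, and let $\ell=c+\beta(u-u_0)$. The set $\{W>\ell\}$ meets the line $n=0$ in a left ray and a right ray. These lie in different components, since otherwise the negative point $(u_0,0)$ would be enclosed. By the two facts, the component of $(u_0,n_0)$ contains one of the rays. Each of these two exclusive alternatives is an open condition on $\beta\in\bbR$.

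For large positive $\beta$ the point $(u_0,n_0)$ is joined to the left ray: move slightly to the left, and then straight down. For large negative $\beta$ it is joined to the right ray. This contradicts the connectedness of $\bbR$. The lemma is proved.

\begin{theo}\label{unique}
For each $\e\geq0$ and $v>0$ there is a measurable map $E\mapsto\s_{\e,v}[E]$ such that every stationary solution of type $(\e,v)$ satisfies
$$\s(m,n)+\lambda_0(0)\,n=\s_{\e,v}[E](m,n)\qquad\mbox{almost surely.}$$
\end{theo}
\noindent{\it Proof.} Take two solutions $\s,\tilde\s$ of type $(\e,v)$. By Lemma \ref{exist} we can also take solutions $\s^j$ of types $(\e,v+1/j)$, $j\geq1$. Couple them all to be conditionally independent given $E$. Their joint law is then invariant under the shift in (c). It suffices to prove that $\s-\tilde\s$ is a multiple of $n$.

The second difference $f_0(u+1)-2f_0(u)+f_0(u-1)$ is nonnegative. By (c) it equals $v$ plus a difference of two identically distributed variables. So its mean is $v$. By Lemma \ref{compare} the function $f_0^j-f_0$ is convex, and its second differences have mean $1/j$. Hence its second derivative tends to zero as a measure, locally and in mean. The same is true of $f_0^j-\tilde f_0$. So $f_0-\tilde f_0$ is affine. Being stationary, it is constant.

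By Lemma \ref{compare} the functions $f_n^j-f_0^j$ increase with $j$. Their limit $g_n$ satisfies $0\leq g_n\leq f_n-f_0$. Let $\s^+$ correspond to $f_n^+=f_0+g_n$. By the previous paragraph, $\s^+$ is a limit of the $\s^j$ corrected by linear functions. So it is convex and satisfies (a). It satisfies (b), with $f_0^+=f_0$, and it satisfies (c) with the parameter $v$.

We have $\lambda_n^+\geq\lambda_n$. By Lemma \ref{mean}, the integrals of $\lambda_0-\lambda_n^+$ and $\lambda_0-\lambda_n$ over any period have the same mean. Hence $\lambda_n^+=\lambda_n$, that is, $f_n-f_0=g_n$. In the same way $\tilde f_n-\tilde f_0=g_n$. The theorem is proved.

\begin{cor}\label{determine}
The heat curve $\G$ is almost surely a measurable function of the areas $I_{m,n}$.
\end{cor}
\noindent
Indeed, the areas determine $\s$ up to a multiple of $n$, which is an additive constant in $\lambda$. The shear is ergodic, so the empirical distribution of the numbers $\lambda(jL^2/T)-j^2L^2/2T$, $j\in\bbZ$, converges to a deterministic law. This fixes the constant. The curve is then given by (\ref{curve}).

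\begin{theo}\label{kpz}
Let $T=L^{3/2}/v$ and $L\to\infty$. Then
$$L^{-1/2}\big(\s(m,n)+\lambda(0)\,n\big)\ \longrightarrow\ \s_{0,v}[E](m,n)$$
in law, locally uniformly in $\bbH$. Jointly with this, $L^{-1/2}(\lambda(\sqrt L\,a)-\lambda(0))$ converges locally uniformly to the function $\lambda_0(a)$ of $\s_{0,v}[E]$.
\end{theo}
\noindent{\it Proof.} By Lemma \ref{exist} the family is tight, and each limit point is a stationary solution of type $(0,v)$ with the term $\lambda_0(0)\,n$ added. Theorem \ref{unique} identifies it. The theorem is proved.

\section{Concluding remarks: from ellipses to tropical cells}

By Theorem \ref{unique}, the amoebas of all tori are realized, up to translations, on one probability space, with the same variables $E_{m,n}$. We describe the two ends of this family. Nothing in this section is used above.

\medskip
{\it Example 1.} For a small smooth potential, first order perturbation theory opens each double point of the free heat curve into an elliptic hole. Its area is $L^2T|\hat\xi|^2/n$, where $\hat\xi$ is the Fourier coefficient that couples the two resonant modes. For white noise $\bbE|\hat\xi|^2=1/LT$, so this approximation gives independent exponential areas with means $L/n$. Theorem \ref{main} says that the nonlinear corrections do not change this law, however large the torus is.

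\medskip
{\it Example 2.} For $\e=0$ the Monge-Amp\`ere measure is purely atomic. The convex cells $\p\s(s)$, of areas $E_{m,n}/n$, fill the region $y>-\lambda_0(a)$ up to a null set. Hence
$$R(a,y)=\max\Big(0,\ \sup_{m\in\bbZ,\ n\geq1}\big(am+yn-\s(m,n)\big)\Big).$$
So the KPZ limit of the heat curve is a tropical curve of infinite degree.

\begin{rem}
Theorem \ref{kpz} concerns increments of the free energy. For $L^{-1/2}(\lambda(0)-\bbE\lambda(0))$ itself we have only tightness. We have also not constructed angle variables for the heat curve. The areas are the actions of the periodic KP-II equation. So it is natural to ask whether, together with independent uniform angles, they determine the noise.
\end{rem}

\end{document}
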